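\documentclass[oneside,reqno]{amsart}
\usepackage{amssymb,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{qn}[thm]{Question}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\tow}{tow}
\DeclareMathOperator{\asdim}{asdim}

\title{Hyperfiniteness for commuting Borel functions with unbounded fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Shinko, Weilacher and Yu proved that countably many commuting bounded-to-one Borel functions generate a hyperfinite equivalence relation. We show that one of the functions may be an arbitrary countable-to-one function. More generally, all of them may have infinite fibers, provided a certain multiplicity $g(n)$, measured after $n$ steps, satisfies $\log^*g(n)=o(n)$. For functions with arbitrary fibers we prove hypersmoothness under the same bound on Borel chromatic numbers, and show that there $o(n)$ cannot be replaced by $O(n)$. As an application, every Borel action of a countable amenable linear group in positive characteristic is hyperfinite. The general countable-to-one case remains open.
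\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Borel equivalence relation is \emph{hypersmooth} if it is the union of an increasing sequence of smooth ones, and \emph{hyperfinite} if these can be taken to have finite classes. The two notions agree when all classes are countable \cite[Theorem 5.1]{DJK}. Dougherty, Jackson and Kechris \cite{DJK} showed that one Borel function always generates a hypersmooth relation. Gao and Jackson \cite{GJ} proved hyperfiniteness for countably many commuting Borel automorphisms. The latter result was recently extended to non-invertible maps.

\begin{thm}[Shinko--Weilacher--Yu \cite{SWY}]\label{thm:swy}
Countably many commuting bounded-to-one Borel functions generate a hyperfinite equivalence relation.
\end{thm}

Since then, R.~Wang \cite{W1} and J.~Wang, Yu and Zhu \cite{WYZ} have shown that the graph generated by finitely many such functions has finite Borel asymptotic dimension, the latter with the sharp bound. Gao, Hu and Zou \cite{GHZ} characterized finite strong Borel asymptotic dimension for commuting countable-to-one functions. They also proved hyperfiniteness for finite-to-one functions when the fiber size of each is bounded by a Borel function invariant under all the others \cite[Theorem 1.9]{GHZ}. Schneider \cite{Sch} proved that the shift on $2^{\N^2}$ is hypersmooth.

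In the other direction, R.~Wang \cite{W2} and Bursics, Imolay-Kocsis, Lyons and Vidny\'anszky \cite{BIKLV} found two commuting Borel functions whose equivalence relation is not hypersmooth. Their examples have uncountable fibers, which leaves the following.

\begin{qn}[see {\cite[Question 1.3]{W2}}]\label{q:main}
Do countably many commuting countable-to-one Borel functions always generate a hyperfinite equivalence relation?
\end{qn}

We give a positive answer under a weak quantitative hypothesis. Let $\tow(0)=1$ and $\tow(n+1)=2^{\tow(n)}$, and let $\log^*m$ be the least $n$ with $m\le\tow(n)$. Call $g:\N\to\N$ \emph{subtower} if
\[
  \log^* g(n)=o(n).
\]
Every fixed iterate of the exponential function is subtower, and so is $\tow(\lfloor\sqrt n\rfloor)$. If $g$ and $h$ are subtower, then so are $g+h$, $gh$, $g^h$ and $n\mapsto g(an+b)$.

Let $f_0,f_1,\ldots$ be a finite or infinite sequence of commuting Borel functions on a standard Borel space $X$. For $u\in\N^i$ write $f^u=f_0^{u_0}\cdots f_{i-1}^{u_{i-1}}$. Call a Borel set $C\subseteq X$ \emph{$i$-tame} if there is a subtower $g$ such that
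\[
  f_i\text{ is at most $g(n)$-to-one on }f^u[C]
  \qquad\text{for all $n\in\N$ and $u\in\{0,\ldots,n\}^i$.}
\]
Only the functions preceding $f_i$ are applied to $C$. In particular, $C$ is $0$-tame exactly when $f_0$ is bounded-to-one on $C$.

\begin{thm}\label{thm:main}
Suppose that for each $i$, the space $X$ is a countable union of $i$-tame sets. Then $f_0,f_1,\ldots$ generate a hyperfinite equivalence relation.
\end{thm}

\begin{cor}\label{cor:main}
Commuting Borel functions $f_0,f_1,\ldots$ generate a hyperfinite equivalence relation in each of the following cases.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The function $f_0$ is countable-to-one and the others are bounded-to-one.
\item For each $i$ there are a Borel $\varphi_i:X\to\N$ and a polynomial $p_i$ such that $f_i$ is at most $k$-to-one on $\{\varphi_i\le k\}$ for every $k$, and
\[
  \varphi_i(f_j(x))\le p_i(\varphi_i(x))\qquad\text{for all $j<i$ and $x\in X$.}
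\]
\item For each $i$ there is a subtower $g$ such that, with $T=f_0\cdots f_i$, every $x\in X$ satisfies $|T^{-n}(T^nx)|\le g(n)$ for all but finitely many $n$.
\end{enumerate}
\end{cor}

Case (1) contains both Theorem \ref{thm:swy} and the countable-to-one case of the Dougherty--Jackson--Kechris theorem. Case (2) contains \cite[Theorem 1.9]{GHZ}. It allows infinite fibers, weakens invariance to a polynomial inequality, and imposes that inequality for only one order of each pair. Every countable-to-one $f_i$ has a function $\varphi_i$ with the first property in (2), so the inequality is the only restriction.

For arbitrary fibers we count colors instead of preimages, and in this setting the subtower bound is the right one. Let a countable commutative monoid $M$ act in a Borel way on $X$, and let $E^X_M$ be the equivalence relation it generates. For $Z\subseteq X$ and a finite $R\subseteq M$ containing the identity, let $\chi_{R,Z}(n)$ be the least number of colors in a Borel coloring of $X$ which is injective on $Ry$ for every $y\in R^nZ$.

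\begin{thm}\label{thm:threshold}\leavevmode
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Suppose $X$ is the union of sets $X_0\subseteq X_1\subseteq\cdots$ such that every function $\chi_{R,X_k}$ is finite-valued and satisfies $\log^*\chi_{R,X_k}(n)=o(n)$. Then $E_M^X$ is hypersmooth.
\item This is false with $O(n)$ in place of $o(n)$, even for a free continuous action of $\N^2$ with all the $X_k$ compact.
\end{enumerate}
\end{thm}

Criteria in terms of finite Borel colorings appear in \cite{Sch} and \cite[Theorems 1.2 and 1.3]{GHZ}. Part (2) is a quantitative version of R.~Wang's counterexample \cite{W2}.

Our method also applies to Weiss's question of whether Borel actions of countable amenable groups are hyperfinite.

\begin{thm}\label{thm:groups}
Every Borel action of a countable group $\Gamma$ has a hyperfinite orbit equivalence relation in each of the following cases.
\begin{enumerate}[label=\textup{(\arabic*)}]
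\item $\Gamma$ has a solvable normal subgroup of finite exponent with abelian quotient.
\item $\Gamma$ is a restricted wreath product $F\wr A$, with $F$ locally finite and $A$ abelian.
\item $\Gamma$ is amenable and linear over a field of positive characteristic.
\end{enumerate}
\end{thm}

Free actions of $(\Z/2\Z)\wr\Z$ were treated in \cite{CJMST}. We do not settle Question \ref{q:main}, even for two finite-to-one functions. Proposition \ref{prop:barrier} indicates one difficulty. Merely allowing an arbitrary $g:\N\to\N$ in Theorem \ref{thm:main} would answer Weiss's question for all finitely generated (locally finite)-by-$\Z$ groups, which to our knowledge is open.

Here is the idea of the proof of Theorem \ref{thm:main}. The graph generated by the $f_i$ may have infinite Borel asymptotic dimension. This happens already for the shift on $[\N]^\N$, whose Borel chromatic number is infinite \cite{KST}. We therefore exhaust the graph by subgraphs which use $f_i$ only on an $i$-tame set. Such a subgraph no longer comes from a monoid action, but its edges still have displacements in $\Z^d$. We call the pieces obtained by confining the displacement to a box \emph{windows}. Tameness makes the windows finite, of subtower size, and enlarging the box defines an action of $\N^{2d}$ on them. As in \cite{Ber,SWY}, we then run a local algorithm. It needs only $O(\log^*N)$ steps on $N$ colors, so it finishes before the growth of the windows can interfere.

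Section \ref{sec:union} proves a union theorem that allows uncountable classes. Section \ref{sec:local} contains the local algorithm and proves Theorem \ref{thm:threshold}(1). Section \ref{sec:windows} introduces windows, which are used in Section \ref{sec:main} for Theorem \ref{thm:main} and in Section \ref{sec:groups} for Theorem \ref{thm:groups}. Section \ref{sec:sharp}, which can be read on its own, proves Theorem \ref{thm:threshold}(2).

\section{Asymptotic dimension and hypersmoothness}\label{sec:union}

Metrics in this paper take values in $\N\cup\{\infty\}$. Each standard Borel space is given a Borel linear order, so that a nonempty finite subset has a least element.

\begin{defn}
Let $\rho$ be a metric on a standard Borel space $X$, let $Z\subseteq X$, and let $D,s\ge1$. A \emph{$(D,s)$-witness for $\rho$ on $Z$} consists of Borel maps $A_0,\ldots,A_s$ from $X$ to the finite subsets of $X$ such that:
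\begin{enumerate}[label=(W\arabic*)]
\item $A_k(y)\subseteq A_l(x)$ whenever $k+\rho(x,y)\le l\le s$;
\item $|A_s(x)|\le D$ for all $x$, and the \emph{radius} $\sup\{\rho(x,y):x\in X,\ y\in A_s(x)\}$ is finite;
\item $A_0(x)\ne\emptyset$ for all $x\in Z$.
\end{enumerate}
\end{defn}

Let $G$ be a locally finite Borel graph on $X$ with path metric $\rho_G$. The inequality $\asdim_B(G)<D$ means that for every $s$ there is a Borel $f:X\to X$ with $\sup_x\rho_G(x,f(x))<\infty$ that takes at most $D$ values on each ball $B_G(x,s)$. In that case $A_k(x)=f[B_G(x,k)]$ defines a $(D,s)$-witness on $X$.

The next theorem therefore extends the union theorem of Conley, Jackson, Marks, Seward and Tucker-Drob \cite[Theorem 1.10]{CJMST}. The idea of correcting each scale using several partitions from the preceding scale comes from that work and from \cite{GMRS}.

\begin{thm}\label{thm:union}
Let $\rho_0\ge\rho_1\ge\cdots$ be metrics on $X$, and let $Z_0\subseteq Z_1\subseteq\cdots$ have union $X$. Suppose that for each $n$ there is $D_n$ such that $\rho_n$ has a $(D_n,s)$-witness on $Z_n$ for every $s$. Then the relation $E=\{(x,y):\exists n\ \rho_n(x,y)<\infty\}$ is Borel and hypersmooth.
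\end{thm}

\begin{proof}
First consider any $(D,s)$-witness for a metric $\rho$. The sets $A_k(x)$ increase with $k$. For $1\le j\le D$, let $\lambda_j(x)$ be the number of $k\le s$ with $|A_k(x)|=j$. If $\lambda_j(x)>0$, let $a_j(x)$ be the common value of these $A_k(x)$. We have:
\begin{enumerate}[label=(\alph*)]
\item $|\lambda_j(x)-\lambda_j(y)|\le2\rho(x,y)$;
\item if $\lambda_j(x)>2\rho(x,y)$, then $a_j(y)$ is defined and equals $a_j(x)$;
\item if $x\in Z$, then $\sum_j\lambda_j(x)=s+1$.
\end{enumerate}
For (a), the number $\tau_j(x)$ of $k\le s$ with $|A_k(x)|<j$ is $1$-Lipschitz by (W1), and $\lambda_j=\tau_{j+1}-\tau_j$. For (b), put $e=\rho(x,y)$ and choose $k$ with $A_{k-e}(x)=A_{k+e}(x)=a_j(x)$. By (W1), $A_k(y)$ lies between these two sets. Item (c) follows from (W2) and (W3).

We construct Borel maps $\pi_{n,i}:X\to X$ for $0\le i\le D_{n+1}$, and integers $R_n$ with $\rho_n(x,\pi_{n,i}(x))\le R_n$ for all $x$. Start with $\pi_{-1,i}=\mathrm{id}$ and $R_{-1}=0$. At stage $n$ put
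\[
  \delta=n+1+2R_{n-1},\qquad s=D_n\bigl(2\delta(D_{n+1}+1)+2R_{n-1}\bigr),
\]
and take a $(D_n,s)$-witness for $\rho_n$ on $Z_n$. For $1\le j\le D_n$ write $x_j=\pi_{n-1,j}(x)$, and set
\[
  h_{j,i}(x)=\begin{cases}a_j(x_j)&\text{if }\lambda_j(x_j)>2\delta(i+1),\\ \emptyset&\text{otherwise.}\end{cases}
\]
Let $\pi_{n,i}(x)$ be the least element of $\bigcup_jh_{j,i}(x)$, or $x$ if this union is empty. We may take $R_n$ to be $R_{n-1}$ plus a bound on the radius. If $x\in Z_n$, the union is nonempty: by (c), some $j$ has $\lambda_j(x)>s/D_n$, and then $\lambda_j(x_j)>2\delta(D_{n+1}+1)$ by (a).

Fix $x\mathrel Ey$. Let $\nu_n$ be the number of $i\in\{1,\ldots,D_{n+1}\}$ with $\pi_{n,i}(x)\ne\pi_{n,i}(y)$. Let $\varepsilon_n$ be $1$ if $\pi_{n,0}(x)\ne\pi_{n,0}(y)$, and $0$ otherwise.

Take $n$ so large that $x,y\in Z_n$ and $\rho_n(x,y)\le n$. Then $\rho_n(x_j,y_j)\le\delta$ for each $j$. By (a), at most one of the thresholds $2\delta(i+1)$ is exceeded by exactly one of $\lambda_j(x_j)$ and $\lambda_j(y_j)$. By (b), it follows that $h_{j,i}(x)\ne h_{j,i}(y)$ for at most one $i$. There is no such $i$ if $x_j=y_j$. On $Z_n$, the map $\pi_{n,i}$ is determined by the $h_{j,i}$. Hence
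\[
  \nu_n+\varepsilon_n\le\nu_{n-1}.
\]
This holds for all large $n$, so $\varepsilon_n$ is eventually $0$.

Conversely, $\pi_{n,0}(x)=\pi_{n,0}(y)$ implies $x\mathrel Ey$. Thus $E$ is the increasing union over $m$ of the smooth relations defined by $\forall n\ge m\ \pi_{n,0}(x)=\pi_{n,0}(y)$.
\end{proof}

\section{Local algorithms without freeness}\label{sec:local}

Fix $d\ge1$. We write $|\cdot|$ for the sup norm, $\one=(1,\ldots,1)$ and $Q_n=\{0,\ldots,n\}^d$. Vectors are compared coordinatewise. A Borel action $(u,x)\mapsto u\cdot x$ of $\N^d$ on $X$ has an associated metric
\[
  \rho(x,y)=\min\{k:u\cdot x=v\cdot y\text{ for some }u,v\in Q_k\}.
\]
Its finite-distance relation is $E^X_{\N^d}$. We use the following standard consequence of Linial's color reduction algorithm.

\begin{thm}[Linial \cite{Lin}]\label{thm:linial}
For every $\Delta$ there is $C$ with the following property. For every $N\ge1$ there are $\ell\le C(1+\log^*N)$ and a rule which selects a maximal independent set in each properly $N$-colored finite graph of degree at most $\Delta$. Whether a vertex is selected depends only on the isomorphism type of its rooted colored ball of radius $\ell$.
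\end{thm}

Given $r$ and a coloring $c$ of $X$, call $x$ \emph{$n$-good} if $c$ is injective on $Q_r\cdot y$ for every $y\in Q_n\cdot x$.

The action need not be free. Like the local stability argument of \cite{SWY}, the next proof moves forward until the short periods stop changing. We track only their real span, which can change at most $d$ times.

\begin{lem}\label{lem:local}
For every $s\ge1$ there are $r,K\ge1$, depending only on $d$ and $s$, with the following property. For every Borel action of $\N^d$ on $X$ and every Borel $N$-coloring $c$ of $X$, there are $t\le K(1+\log^*N)$ and a Borel $f:X\to X$ such that $f(x)\in Q_t\cdot x$ for all $x$, and
\[
  |f[Q_s\cdot x]|\le(d+1)5^d\qquad\text{whenever $x$ is $t$-good.}
\]
\end{lem}

\begin{proof}
Put $a_0=1$, $a_{j+1}=s+3da_j$ and $r=a_{d+1}$. Take $\ell$ from Theorem \ref{thm:linial} for $\Delta=(2r+1)^d$ and $N$. Set
\[
  L=(\ell+5)r,\qquad m_j=(2j+1)L,\qquad t=m_{d+1}+s.
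\]
Then $t\le K(1+\log^*N)$ for a suitable $K$. We repeatedly use that
\begin{equation}\label{eq:forward}
  p\cdot x=p'\cdot x\implies(p+u)\cdot x=(p'+u)\cdot x\qquad(p,p',u\in\N^d).
\end{equation}

\emph{Step 1: stabilizing the periods.} For $j\le d+1$, call $v\in\Z^d$ a \emph{$j$-period} of $x$ if $|v|\le a_j$ and $(m_j\one+v)\cdot x=(m_j\one)\cdot x$. Let $V_j(x)\subseteq\R^d$ be the span of the $j$-periods. By \eqref{eq:forward},
\[
  V_j(x)\subseteq V_j(u\cdot x)\subseteq V_{j+1}(x)\qquad(u\in Q_s,\ j\le d).
\]
Let $j(x)\le d$ be the least $j$ with $V_j(x)=V_{j+1}(x)$. If $y,y'\in Q_s\cdot x$ and $j(y)=j(y')=j$, then
\[
  V_j(y)\subseteq V_{j+1}(x)\subseteq V_{j+1}(y')=V_j(y').
\]
By symmetry, $V_j(y)=V_j(y')$.

\emph{Step 2: dividing by the periods.} Fix $y$, and write $j=j(y)$, $a=a_j$, $m=m_j$, $V=V_j(y)$ and $\Lambda=V\cap\Z^d$. Choose a basis $v_1,\ldots,v_k$ of $V$ consisting of $j$-periods of $y$, and let $\Lambda_0$ be the group it generates. Each point of $V$ is within $da$ of $\Lambda_0$.

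We claim that $q\cdot y=q'\cdot y$ whenever $q,q'\ge(m+da)\one$ and $q'-q\in\Lambda_0$. Write $q'-q=\sum n_iv_i$. Join $0$ to $(n_i)$ by a path of unit steps in $\Z^k$ that stays within distance $1$ of the straight segment. This gives a path from $q$ to $q'$ with steps $\pm v_i$ that stays within $da$ of the segment from $q$ to $q'$. All its points are therefore $\ge m\one$, and the claim follows from \eqref{eq:forward}.

For $p\ge da\one$, let $o_y(p)$ be the least element of
\[
  \{(p+\lambda)\cdot y:\lambda\in\Lambda,\ |\lambda|\le da\}.
\]
These $\lambda$ represent all cosets of $\Lambda_0$ in $\Lambda$. So by the claim, $o_y(p)=o_y(p')$ whenever $p,p'\ge(m+2da)\one$ and $p-p'\in\Lambda$. Since $2da\le r$, the formula
\[
  \bar o_y(q+\Lambda)=o_y\bigl((m+L)\one+q\bigr)\qquad(q\in\Z^d,\ |q|\le(\ell+4)r)
\]
gives a well-defined partial function on $\Z^d/\Lambda$. All vectors applied to $y$ in this formula belong to $Q_{m_{j+1}}$.

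\emph{Step 3: choosing a marker.} Give $\Z^d/\Lambda\subseteq\R^d/V$ the quotient norm. Let $H$ be the graph on $\Z^d/\Lambda$ joining distinct points at distance at most $s$. An element of norm at most $s$ has a representative in $\Z^d$ of norm at most $s+da\le r$. Hence $H$ has degree at most $\Delta$. Moreover, each point of the ball $B=B_H(0,\ell+2)$ has a representative of norm at most $(\ell+2)r$.

Suppose $y$ is $m_{d+1}$-good. We check that $c\circ\bar o_y$ properly colors the induced graph on $B$. Adjacent points $z,z'\in B$ have representatives $q,q'$ with $|q|\le(\ell+2)r$ and $|q-q'|\le s+da$. Therefore $\bar o_y(z)=p\cdot y$ and $\bar o_y(z')=p'\cdot y$ for some $p,p'\in Q_{m_{j+1}}$ with
\[
  p'-p\notin V,\qquad|p'-p|\le s+3da=a_{j+1}\le r.
\]
If $p\cdot y=p'\cdot y$, then \eqref{eq:forward} would put $p'-p$ in $V_{j+1}(y)=V$. So these two points are distinct. Both lie in $Q_r\cdot(\min(p,p')\cdot y)$, so they have different colors.

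Let $I_y\subseteq B$ be the maximal independent set given by Theorem \ref{thm:linial}. Let $z_y$ be the first element of $I_y$ that is equal or adjacent to $0$, in a fixed enumeration of $\Z^d/\Lambda$. Define $f(y)=\bar o_y(z_y)$. If $y$ is not $m_{d+1}$-good, put $f(y)=y$. There are only finitely many possibilities for $j$ and $V$, so $f$ is Borel. Also $f(y)\in Q_t\cdot y$.

\emph{Step 4: counting values.} Let $x$ be $t$-good, so that all points of $Q_s\cdot x$ are $m_{d+1}$-good. It suffices to show that for each $j$, the function $f$ takes at most $5^d$ values on the points $y\in Q_s\cdot x$ with $j(y)=j$.

Fix such a point $y=u\cdot x$, and let $y'=u'\cdot x$ be another, where $u,u'\in Q_s$. By Step 1 they have the same $V$, and hence the same $H$. Let $w=u'-u+\Lambda$, which has norm at most $s$. From the definitions,
\[
  \bar o_{y'}(z)=\bar o_y(z+w)\qquad(z\in B).
\]
The $\ell$-balls of $H$ around $z_{y'}$ and $z_{y'}+w$ both lie in $B$. Translation by $w$ matches the $y'$-coloring of the first with the $y$-coloring of the second. Thus $z_{y'}+w\in I_y$, and $f(y')=\bar o_y(z_{y'}+w)$.

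The point $z_{y'}+w$ has norm at most $2s$, and distinct points of $I_y$ are more than $s$ apart. By comparing volumes in $\R^d/V$, at most $5^d$ points of $I_y$ have norm at most $2s$.
\end{proof}

\begin{prop}\label{prop:witness}
For every $s\ge1$ there are $r,K\ge1$, depending only on $d$ and $s$, with the following property. Let $\N^d$ act in a Borel way on $X$, let $c$ be a Borel $N$-coloring of $X$, and let $n\ge K(1+\log^*N)$. Then $\rho$ has a $((d+1)5^d,s)$-witness on the set of $n$-good points, with $A_s(x)\subseteq Q_n\cdot x$ for all $x$.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:local} with $2s$ in place of $s$, and increase $K$ by $4s$, so that $n\ge t+4s$. For $k\le s$ put
\begin{align*}
  P_k(x)&=\{(s\one+w)\cdot x:w\in\Z^d,\ |w|\le k\},\\
  A_k(x)&=\{f((2s\one)\cdot y):y\in P_k(x)\text{ and $y$ is $(t+2s)$-good}\}.
\end{align*}
Suppose $u\cdot x=v\cdot y$ with $u,v\in Q_e$ and $k+e\le s$. For $|w|\le k$ we have $s\one+w\ge v$, so $(s\one+w)\cdot y=(s\one+w-v+u)\cdot x$. Thus $P_k(y)\subseteq P_{k+e}(x)$, which gives (W1).

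If $A_s(x)\ne\emptyset$, then some point of $Q_{2s}\cdot x$ is $(t+2s)$-good. It follows that $x'=(2s\one)\cdot x$ is $t$-good. Since $A_s(x)\subseteq f[Q_{2s}\cdot x']\subseteq Q_n\cdot x$, we get (W2). Finally, if $x$ is $n$-good, then $(s\one)\cdot x$ is $(t+2s)$-good, which gives (W3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:threshold}(1)]
Enumerate $M$, allowing repetitions. Its first $k+1$ elements define an action of $\N^{k+1}$, with metric $\rho_k$. These metrics decrease, and the union of their finite-distance relations is $E_M^X$.

Fix $k$ and $s$, and take $r,K$ from Proposition \ref{prop:witness} with $d=k+1$. Let $R$ be the image of $Q_r$ in $M$. By hypothesis there is $n$ with $n\ge K(1+\log^*\chi_{R,X_k}(n))$. For a coloring attaining $\chi_{R,X_k}(n)$, every point of $X_k$ is $n$-good. So $\rho_k$ has a $((k+2)5^{k+1},s)$-witness on $X_k$, and Theorem \ref{thm:union} applies.
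\end{proof}

\section{Windows}\label{sec:windows}

\begin{defn}
A \emph{$\Z^d$-graph} on $X$ is a set $\cG\subseteq X\times\{-b,\ldots,b\}^d\times X$, for some $b\ge1$, that is closed under $(x,w,y)\mapsto(y,-w,x)$. Its \emph{underlying graph} $G$ joins distinct points $x,y$ when $(x,w,y)\in\cG$ for some $w$. Its \emph{cover} is the graph on $X\times\Z^d$ joining $(x,p)$ to $(y,p+w)$ for all $(x,w,y)\in\cG$ and $p\in\Z^d$.

For a box $I\subseteq\Z^d$, an \emph{$I$-window} is a connected component of the restriction of the cover to $X\times I$. Let $\beta(n)$ be the supremum of the sizes of the $Q_n$-windows.
\end{defn}

Suppose $\cG$ is Borel, $d\ge1$, and $\beta$ is finite-valued. All neighbors of $(x,b\one)$ lie in one $Q_{2b}$-window, so $G$ and the cover are locally finite.

For $a\in\N^d$ write $[0,a]=\{p\in\N^d:p\le a\}$. Let $W$ be the standard Borel space of pairs $(a,P)$, where $a\in\N^d$ and $P$ is a $[0,a]$-window. The monoid $\N^{2d}=\N^d\times\N^d$ acts on $W$ in a Borel way by
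\[
  (u,v)\cdot(a,P)=\bigl(a+u+v,\ \text{the $[0,a+u+v]$-window containing }P+u\bigr).
\]
Here $P+u$ is the translate of $P$ in the second coordinate. Let $\rho$ be the metric of this action. Define $\iota:X\to W$ by $\iota(x)=(0,P)$, where $P$ is the $\{0\}$-window containing $(x,0)$. Then
\begin{equation}\label{eq:iota}
  (u,v)\cdot\iota(x)=\bigl(u+v,\ \text{the $[0,u+v]$-window containing }(x,u)\bigr).
\end{equation}
Write $\Omega_n(x)=(Q_n\times Q_n)\cdot\iota(x)$.

\begin{lem}\label{lem:iota}\leavevmode
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\rho(\iota(x),\iota(y))\le2b\,\rho_G(x,y)$.
\item If $(a,P)\in\Omega_n(x)$, then the projection of $P$ to $X$ is a $G$-connected set of size at most $\beta(2n)$ containing $x$.
\item $\iota$ is a Borel reduction of the connectedness relation of $G$ to $E^W_{\N^{2d}}$.
\end{enumerate}
\end{lem}

\begin{proof}
If $(x,w,y)\in\cG$, then $(x,b\one)$ and $(y,b\one+w)$ lie in the same $Q_{2b}$-window. So by \eqref{eq:iota},
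\[
  (b\one,b\one)\cdot\iota(x)=(b\one+w,b\one-w)\cdot\iota(y).
\]
This gives (1). Item (2) is immediate from \eqref{eq:iota}, and (3) follows from (1) and (2).
\end{proof}

\begin{thm}\label{thm:windows}
If $\cG$ is a Borel $\Z^d$-graph for which $\beta$ is subtower, then
\[
  \asdim_B(G)<(2d+1)5^{2d}.
\]
\end{thm}

\begin{proof}
Fix $s\ge1$, and take $r,K$ from Proposition \ref{prop:witness} for the monoid $\N^{2d}$ and the scale $2bs$.

For $n\ge r$, join two distinct points of $W$ if they lie in a common set $\Omega_{2n}(x)$. By Lemma \ref{lem:iota}(2), this graph is Borel and has degree less than
\[
  N(n)=1+\beta(4n)(2n+1)^{2d}.
\]
A Borel graph of degree less than $N$ has a Borel proper $N$-coloring \cite[Proposition 4.6]{KST}. For such a coloring, every $\iota(x)$ is $n$-good. Since $N$ is subtower, we can fix $n\ge r$ with $n\ge K(1+\log^*N(n))$. Let $(A_k)_{k\le2bs}$ be the resulting witness.

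For $x\in X$, let $(a,P)$ be the least element of $A_0(\iota(x))\subseteq\Omega_n(x)$. Let $f(x)$ be the least element of the projection of $P$ to $X$. By Lemma \ref{lem:iota}(2), $\rho_G(x,f(x))\le\beta(2n)$. If $y\in B_G(x,s)$, then $A_0(\iota(y))\subseteq A_{2bs}(\iota(x))$ by Lemma \ref{lem:iota}(1) and (W1). So $f$ takes at most $(2d+1)5^{2d}$ values on $B_G(x,s)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Let $f_0,\ldots,f_{d-1}$ be commuting functions on a set $X$, and let $C_0,\ldots,C_{d-1}\subseteq X$. Let $\cG(C_0,\ldots,C_{d-1})$ be the $\Z^d$-graph consisting of the triples $(x,e_i,f_i(x))$ with $x\in C_i$, together with their reversals. Here $e_0,\ldots,e_{d-1}$ is the standard basis. The next lemma is purely combinatorial.

\begin{lem}\label{lem:count}
Let $n\in\N$ and $q\ge1$. Suppose that each $f_i$ is at most $q$-to-one on $\bigcup\{f^u[C_i]:u\in\{0,\ldots,n\}^i\}$. Then every $Q_n$-window of $\cG(C_0,\ldots,C_{d-1})$ has at most $B_d$ elements, where
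\[
  B_0=1,\qquad B_d=(2qB_{d-1})^{n+1}.
\]
\end{lem}

\begin{proof}
We use induction on $d$. For $d=0$ there are no edges. For $d\ge1$, let $\cG'$ be the $\Z^{d-1}$-graph defined by $f_1,\ldots,f_{d-1}$ and the sets $C_i'=\bigcup_{j\le n}f_0^j[C_i]$. These data satisfy the hypothesis with the same $n$ and $q$. So with $Q'=\{0,\ldots,n\}^{d-1}$, each $Q'$-window of $\cG'$ has at most $B=B_{d-1}$ elements.

Write the vertices of the cover of $\cG(C_0,\ldots,C_{d-1})$ as $(x,j,p)$, with $j\in\Z$ and $p\in\Z^{d-1}$. For $k\le n$, call a $(\{0,\ldots,k\}\times Q')$-window a \emph{$k$-piece}. Its \emph{top} is the set of its vertices with $j=k$. On a $k$-piece consider the map
\[
  (x,j,p)\mapsto(f_0^{k-j}(x),p).
\]
It identifies the two ends of each $f_0$-edge. By commutativity, it sends every other edge to an edge of the cover of $\cG'$. So its image lies in one $Q'$-window of $\cG'$. The map is injective on the top, which therefore has at most $B$ vertices.

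We now show by induction on $k$ that a $k$-piece has at most $(2qB)^{k+1}$ vertices. A $0$-piece equals its top. For $k\ge1$, a $k$-piece with empty top is a $(k-1)$-piece. Otherwise, deleting the top leaves a union of $(k-1)$-pieces, each attached to the top by an $f_0$-edge. There are at most $qB$ such edges, since $f_0$ is at most $q$-to-one on $C_0$. Hence the piece has at most
\[
  B+qB(2qB)^k\le(2qB)^{k+1}
\]
vertices. Taking $k=n$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If the sequence of functions is finite, extend it by identity maps. Each $f_i$ is bounded-to-one on each $i$-tame set, and so is countable-to-one. Thus the generated relation $E$ has countable classes.

Finite unions of $i$-tame sets are $i$-tame. We may therefore write $X=\bigcup_dC_{i,d}$, with $C_{i,d}$ being $i$-tame and increasing in $d$. For $d\ge1$ let $\cG_d=\cG(C_{0,d},\ldots,C_{d-1,d})$, with underlying graph $G_d$. These graphs are Borel and increasing, and their union generates $E$.

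Fix $d$, and choose one subtower $g\ge1$ witnessing the tameness of all $C_{i,d}$ with $i<d$. For every $n$, Lemma \ref{lem:count} applies with $q=(n+1)^dg(n)$. The resulting bound $B_d$ is a subtower function of $n$. So $\asdim_B(G_d)<\infty$ by Theorem \ref{thm:windows}. By Theorem \ref{thm:union}, $E$ is hypersmooth, and hence hyperfinite.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(1) By the Lusin--Novikov theorem, $X$ is a countable union of Borel sets on which $f_0$ is injective. For $i\ge1$, the space $X$ is itself $i$-tame.

(2) We may assume that $p_i$ has coefficients in $\N$ and that $p_i(k)\ge k$. Let $C=\{\varphi_i\le k\}$ and $u\in\{0,\ldots,n\}^i$. On $f^u[C]$, the function $\varphi_i$ is bounded by the result of applying $p_i$ to $k$ a total of $in$ times. This bound is at most doubly exponential in $n$, so $C$ is $i$-tame.

(3) Let $C_k$ be the Borel set of those $x$ for which the inequality holds for all $n\ge k$. These sets cover $X$. If $u\in\{0,\ldots,n\}^i$, then $f_if^u(x)=f_if^u(x')$ implies $T^{n+k+1}x=T^{n+k+1}x'$. So $f_if^u$ is at most $g(n+k+1)$-to-one on $C_k$, and therefore $f_i$ is at most $g(n+k+1)$-to-one on $f^u[C_k]$. Thus $C_k$ is $i$-tame.
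\end{proof}

\section{Group actions}\label{sec:groups}

Let $\Gamma$ be a group with a finite symmetric generating set $\Sigma$, acting in a Borel way on $X$. Given a homomorphism $\alpha:\Gamma\to\Z^d$, the triples $(x,\alpha(\sigma),\sigma x)$ with $\sigma\in\Sigma$ form a Borel $\Z^d$-graph. Its underlying graph is the Schreier graph.

\begin{lem}\label{lem:group}
For every $n$ there is a subgroup $L_n\le\ker\alpha$, generated by at most $|\Sigma|(2n+1)^d$ elements, such that $\beta(n)\le(2n+1)^d|L_n|$.
\end{lem}

\begin{proof}
For $v\in\alpha[\Gamma]$ choose $t_v\in\alpha^{-1}(v)$, with $t_0=1$. Let $L_n$ be generated by the elements $t_{v+\alpha(\sigma)}^{-1}\sigma t_v$ with $|v|\le n$ and $\sigma\in\Sigma$.

Every vertex in the $Q_n$-window of $(x,p)$ has the form $(\gamma x,p+\alpha(\gamma))$, where $\gamma=\sigma_l\cdots\sigma_1$ and $|\alpha(\sigma_j\cdots\sigma_1)|\le n$ for all $j$. By telescoping, $\gamma\in t_{\alpha(\gamma)}L_n$. This gives the bound.
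\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:groups}]
Say that a group is \emph{small} if the orders of its $m$-generated subgroups are bounded by a fixed iterate of the exponential function in $m$.

A solvable group of exponent $e$ is small. Indeed, in an $m$-generated subgroup, the commutator subgroup has index at most $e^m$, and so has at most $me^m$ generators by Schreier's formula. Now use induction on the derived length. A direct sum of copies of a finite group $F_0$ is also small, since each $m$-generated subgroup embeds in $F_0^{|F_0|^m}$.

We claim that each finitely generated $\Gamma_1\le\Gamma$ has a finite-index subgroup $\Gamma_0$ admitting a homomorphism to some $\Z^d$ with small kernel.
\begin{itemize}
\item In case (1), take the preimage of a torsion-free subgroup of finite index in the abelian quotient of $\Gamma_1$.
\item In case (2), the same choice works, because $\Gamma_1\le F_0\wr A$ for some finite $F_0\le F$.
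\item In case (3), $\Gamma_1$ is virtually solvable by the Tits alternative \cite{Tits}. By the Lie--Kolchin--Mal'cev theorem \cite{Weh}, a finite-index subgroup is triangularizable over the algebraic closure of the field. Unitriangular groups in positive characteristic are nilpotent of finite exponent, so this subgroup falls under case (1).
\end{itemize}

By Lemma \ref{lem:group} and Theorem \ref{thm:windows}, the Schreier graph of $\Gamma_0$ has finite Borel asymptotic dimension. So does that of $\Gamma_1$. To see this, note that for every $s$ there is $s'$ such that each $\Gamma_1$-ball of radius $s$ is covered by $[\Gamma_1:\Gamma_0]$ many $\Gamma_0$-balls of radius $s'$. Finally, write $\Gamma$ as an increasing union of finitely generated subgroups and apply Theorem \ref{thm:union}.
\end{proof}

The same construction shows what is involved in removing the rate from Theorem \ref{thm:main}.

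\begin{prop}\label{prop:barrier}
Let $\Gamma$ be finitely generated, and suppose it has a homomorphism to $\Z$ with locally finite kernel. Then the orbit relation of any Borel action of $\Gamma$ is Borel reducible to the relation generated by two commuting finite-to-one Borel functions. These functions satisfy the hypothesis of Theorem \ref{thm:main} if arbitrary $g:\N\to\N$ are allowed in the definition of tameness.
\end{prop}

\begin{proof}
By Lemma \ref{lem:group}, $\beta$ is finite-valued. Lemma \ref{lem:iota}(3) gives a reduction to the action of $\N^2$ on $W$. The preimages of $(a,P)$ under either generator correspond to disjoint nonempty subsets of $P$, so there are at most $\beta(a)$ of them. Each generator increases $a$ by one. Hence the sets $\{(a,P):a\le k\}$ satisfy the tameness condition with $g(n)=\beta(k+n+1)$.
\end{proof}

\section{Sharpness of the subtower bound}\label{sec:sharp}

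We now prove Theorem \ref{thm:threshold}(2). Both the parity obstruction and the use of products of shift graphs are taken from R.~Wang's analysis \cite{W2} of an example of Schneider \cite{Sch}. That analysis uses the Galvin--Prikry theorem, which gives no control over the sizes of the alphabets. We use a partition theorem for products of finite sets instead.

\begin{lem}[R.~Wang {\cite[Lemma 2.1]{W2}}]\label{lem:parity}
Let $E$ be hypersmooth on $X$, and let $\theta:E\to\Z/2\Z$ be a Borel cocycle. There are Borel $h_n:X\to\Z/2\Z$ such that, whenever $x\mathrel Ey$, we have $h_n(x)-h_n(y)=\theta(x,y)$ for all large $n$.
\end{lem}

\begin{proof}
We recall the argument. Let $F\subseteq E$ be smooth. Relate $(x,i)$ and $(y,j)$ in $X\times\Z/2\Z$ if $x\mathrel Fy$ and $i-j=\theta(x,y)$. There are exactly two classes over each $F$-class.

This relation is smooth. Otherwise $E_0$ would reduce to it \cite{HKL}. By generic ergodicity of $E_0$, the reduction would send a comeager set into two classes, which is impossible. Take a real-valued Borel complete invariant $q$, and let $h(x)$ be the $i$ with $q(x,i)<q(x,1-i)$. Then $h(x)-h(y)=\theta(x,y)$ on $F$. Apply this to each term of a smooth exhaustion of $E$.
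\end{proof}

Let $P_0,P_1,\ldots$ be nonempty finite graphs, and put $t_i=\prod_{j<i}|P_j|$. A \emph{subproduct} is a set $B=\prod_iB_i$ with $\emptyset\ne B_i\subseteq P_i$. Write $\chi(B_i)$ for the chromatic number of the induced subgraph, which is a subadditive function of $B_i$.

The next lemma is of the type proved in \cite{DLT,SZ}. We give a proof because we need the explicit bound.

\begin{lem}\label{lem:ramsey}\leavevmode
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Let $B$ be a subproduct, let $U\subseteq B$ be relatively open, and let $m\in\N$. There is a subproduct $B'\subseteq B$ on which membership in $U$ depends only on the first $m$ coordinates, such that $B_i'=B_i$ for $i<m$ and $\chi(B_i')\ge2^{-t_i^2}\chi(B_i)$ for $i\ge m$.
\item Given countably many Borel subsets of $\prod_iP_i$, there is a subproduct $B$ in which they are all relatively clopen, such that $\chi(B_i)\ge2^{-(i+1)t_i^2}\chi(P_i)$ for all $i$.
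\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose first that $U$ is clopen, so that it depends on the first $k$ coordinates for some $k\ge m$. Treat $i=k-1,\ldots,m$ in turn. At step $i$, membership in $U$ depends on the first $i+1$ coordinates. Each $p\in B_i$ then determines the set of initial segments of length $i$ which, followed by $p$, lead into $U$. This divides $B_i$ into at most $2^{t_i}$ classes. Keep a class of largest chromatic number. This removes the dependence on coordinate $i$, and loses a factor of at most $2^{t_i}$.

Now let $U$ be the increasing union of clopen sets $U_k$. Fix $u\in\prod_{i<m}B_i$, with cylinder $[u]$. Apply the preceding paragraph to $B$ and each $U_k$ separately, obtaining subproducts $B^k$. If $[u]\cap B^k\subseteq U_k$ for some $k$, pass to this $B^k$.

Otherwise $[u]\cap B^k\cap U_k=\emptyset$ for all $k$. Take a subsequence along which each factor $B_i^k$ is eventually constant, and pass to the product $B^\infty$ of the eventual values. Then $[u]\cap B^\infty$ misses $U$. Indeed, suppose it contained a point of $U_j$. A long initial segment of this point would extend to a point of $[u]\cap B^k\cap U_j$ for all large $k$ in the subsequence, a contradiction.

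In both cases, membership in $U$ has become constant on $[u]$, at the cost of a factor $2^{t_i}$ in each coordinate $i\ge m$. Repeat this for each $u$. There are at most $t_m\le t_i$ of them.

(2) Enlarge the given family to a countable well-ordered family in which every set is clopen, the complement of an earlier set, or a union of earlier sets. Assign distinct natural numbers $m(U)$ to its members.

Shrink the product by recursion along the well-order, taking intersections at limit stages. When $U$ is reached, all earlier sets are relatively clopen, so $U$ is relatively open. Apply (1) with $m=m(U)$ to make it relatively clopen. The $i$th factor changes only when $m(U)\le i$, and hence at most $i+1$ times in the whole recursion. This gives the bound.
\end{proof}

Let $[N]^L$ be the set of strictly increasing $L$-tuples from $\{0,\ldots,N-1\}$. The \emph{shift graph} on $[N]^L$ joins the first $L$ entries of each increasing $(L+1)$-tuple to its last $L$ entries. For $L=1$ it is complete.

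We recall the classical bound of Erd\H os and Hajnal. A proper $q$-coloring of $[N]^{L+1}$ gives a proper $2^q$-coloring of $[N]^L$: color a tuple by the set of colors of its extensions by one larger entry. Consequently
\begin{equation}\label{eq:shift}
  \chi\bigl([\tow(2L)]^L\bigr)\ge\tow(L+1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:threshold}(2)]
Put $L_i=4^{i+1}$ and $N_i=\tow(2L_i)$, and let
\[
  Y_k=\prod_{i:\,L_i>k}[N_i]^{L_i-k},\qquad X=\bigsqcup_kY_k,\qquad X_k=\bigsqcup_{l\le k}Y_l.
\]
Call the tuples making up a point of $Y_k$ its \emph{rows}, and call $k$ its \emph{level}. Define $S,T:Y_k\to Y_{k+1}$ by deleting the last entry of every row and the first entry of every row, respectively. A row that becomes empty is discarded.

These maps are continuous and commute. Given $x$, the level of $S^aT^bx$ determines $a+b$, and the first entry of any surviving row determines $b$. So the action of $\N^2$ is free.

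\emph{The colorings.} Fix $R$ and $k$. All points of $R^{n+1}X_k$ have level at most $l$, for some $l=O(n)$. Let $i$ be least with $L_i>l$, so that $L_i=O(n)$. Color each point of $X_l$ by its level together with the first entry of its $i$th row. Use one further color outside $X_l$. This coloring is injective on $R^{n+1}x$ for every $x\in X_k$. Hence $\chi_{R,X_k}(n)\le(l+1)N_i+1$, and $\log^*\chi_{R,X_k}(n)=O(n)$.

\emph{Failure of hypersmoothness.} Let $P_i$ be the shift graph on $[N_i]^{L_i}$, so that $Y_0=\prod_iP_i$. We first check that
\begin{equation}\label{eq:room}
  \chi(P_i)>2^{(i+2)t_i^2}\qquad\text{for all }i.
\end{equation}
For $i=0$ this is clear from \eqref{eq:shift}. For $i\ge1$, put $\tau=\tow(2L_{i-1}+2)$. Then $t_i\le N_{i-1}^{N_{i-1}}\le\tau$, and $(i+2)t_i^2\le\tau^3\le2^\tau$. So the right side of \eqref{eq:room} is at most $\tow(2L_{i-1}+4)\le\tow(L_i)$, and \eqref{eq:shift} applies.

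By freeness, there is a well-defined Borel cocycle on $E=E^X_{\N^2}$ given by
\[
  \theta(x,y)=b-b'\bmod2\qquad\text{when }S^aT^bx=S^{a'}T^{b'}y.
\]
It satisfies $\theta(Sx,Tx)=1$. Suppose $E$ is hypersmooth, and take $h_n$ from Lemma \ref{lem:parity}. The Borel sets
\[
  U_n=\{x\in Y_0:h_n(Sx)\ne h_n(Tx)\}
\]
cover $Y_0$. Also put $U_n'=\{x\in Y_0:h_n(Sx)=0\}$ and $V_n=\bigcap_{k\ge n}U_k$. The sets $V_n$ increase to $Y_0$.

Apply Lemma \ref{lem:ramsey}(2) to all the sets $V_n$ and $U_n'$. By compactness, the resulting subproduct lies in a single $V_n$, and so in $U_n$. Next apply Lemma \ref{lem:ramsey}(1) to $U_n'$ with $m=0$. We obtain a subproduct $B\subseteq U_n$ on which $h_n\circ S$ is constant. By \eqref{eq:room}, $\chi(B_i)>1$ for all $i$.

Each $B_i$ therefore contains an edge of the shift graph. Choosing one in every coordinate gives $x,x'\in B$ with $Tx=Sx'$. But then
\[
  h_n(Sx')=h_n(Tx)\ne h_n(Sx),
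\]
which contradicts the constancy of $h_n\circ S$ on $B$.
\end{proof}

\end{document}
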